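# The critical exponent of disordered copolymer and pinning models with stretched exponential excursions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A polymer carrying random charges undergoes a localization transition at an interface. Disorder can change the critical behavior of this transition, but the new exponents have been known only through bounds. We determine them for copolymer and pinning models in which an excursion of length $n$ has probability $\exp(-An^\kappa)$, up to polynomial factors, with $\kappa$ below an absolute constant. The critical exponent of the free energy exists and is given by a root of an explicit equation in Wright functions. At the critical point, $\log Z_n/(An^\kappa)$ converges to an explicit non-Gaussian law. Both results hold at every coupling strength, and the answers depend only on $\kappa$. For the remaining $\kappa<1/2$ we obtain the same formulas, assuming that one bounded numerical sequence converges.

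## 1. Introduction

### 1.1. The models

Let $\tau=\{\tau_k\}_{k\ge0}$ be a renewal process with law $\mathbf P$ and $\tau_0=0$. Its points are the contacts of a polymer with an interface, and the intervals $(\tau_{k-1},\tau_k]$ are the excursions. We assume that $K(n):=\mathbf P(\tau_1=n)$ is positive for all $n\ge1$, sums to one, and satisfies
$$\log K(n)=-An^\kappa+O(\log(n+1)),\qquad A>0,\quad 0<\kappa<\tfrac12. \tag{1.1}$$
The charges $\{\omega_i\}_{i\in\mathbb Z}$ are i.i.d. under $\mathbb P$. They are centered, with unit variance and with all exponential moments finite.

In the *pinning model*, a site is *active* if it belongs to $\tau$. In the *copolymer model*, the excursions receive independent fair signs, and a site is active if it lies in a negative excursion. For $\beta>0$ and $h\in\mathbb R$, set
$$Z_n:=\mathbf E\Big[\exp\Big(\sum_{1\le i\le n,\ i\text{ active}}(\beta\omega_i+h)\Big);\ n\in\tau\Big].$$
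An excursion $(a,b]$ thus has weight $K(b-a)\Phi(a,b)$, where
$$\Phi(a,b)=e^{\beta\omega_b+h}\quad\text{(pinning)},\qquad \Phi(a,b)=\tfrac12\Big(1+e^{\sum_{a<i\le b}(\beta\omega_i+h)}\Big)\quad\text{(copolymer)}.$$
The copolymer Hamiltonian of [2] is obtained on replacing $(\beta,h,\omega)$ by $(2\lambda,-2\lambda h,-\omega)$. We write $Z_{u,v}$ for the partition function of the segment $[u,v]$.

### 1.2. The free energy and its critical exponent

Since $Z_{u,w}\ge Z_{u,v}Z_{v,w}$, the free energy
$$\mathsf f(h):=\lim_n\tfrac1n\mathbb E\log Z_n=\sup_n\tfrac1n\mathbb E\log Z_n$$
exists. It is nonnegative, convex and nondecreasing, and $h_c:=\sup\{h:\mathsf f(h)=0\}$ is finite.

For the copolymer, $h_c<0$. Indeed, at $h=0$ we have $\mathbb E\log\Phi\ge\mathbb E\log\cosh(\beta\omega_1/2)>0$. As $\tau$ has positive density, Jensen's inequality gives $\mathsf f(0)>0$.

We denote by $\mathcal C_n(h):=\partial_h\mathbb E\log Z_n$ the mean number of active sites.

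A central question for these models is how $\mathsf f(h_c+u)$ vanishes as $u\searrow0$, and whether the answer is universal. For power-law $K$, universality is known when the coupling tends to zero. This is due to Bolthausen and den Hollander [1] and Caravenna and Giacomin [2] for copolymers, and to Caravenna, Toninelli and Torri [4] for pinning. These results do not identify the critical behavior. Giacomin and Toninelli [8] proved that $\mathsf f(h_c+u)\le Cu^2$. An essential singularity has been predicted [7, 17], and proved for hierarchical toy models [5, 10].

The closest work to ours is that of Lacoin [13] on pinning with $K(n)\sim c\exp(-n^\kappa)$. Without disorder this transition is of first order. For Gaussian charges, Lacoin showed that it remains so when $\kappa>1/2$, whereas for $\kappa<1/2$
$$c\,\big(u/|\log u|\big)^{(1-\kappa)/\kappa}\le\mathsf f(h_c+u)\le C\,u^{2(1-\kappa)}. \tag{1.2}$$
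So disorder produces a new transition of finite order. The existence and the value of its exponent were left open.

### 1.3. The main result

The answer involves the entire functions of Wright [20],
$$W_\mu(z):=\sum_{k\ge0}\frac{z^k}{k!\,\Gamma(\mu-\kappa k)}=\frac1{2\pi i}\int_{\rm Hankel}e^{p+zp^\kappa}p^{-\mu}\,dp,\qquad W_\mu'=W_{\mu-\kappa}. \tag{1.3}$$
Let $\zeta$ be the smallest positive zero of $W_{1-\kappa}$. Let $s$ be the largest real zero of
$$\chi(t):=\Big[W_{1+t}W_{1+t-\kappa}+\zeta\,\big(W_{1+t}W_{1+t-2\kappa}-W_{1+t-\kappa}^2\big)\Big](\zeta). \tag{1.4}$$
That these zeros exist, with $s>0$, is part of the conclusions below.

**Theorem 1.1.** *There is an absolute constant $\kappa_0>0$ such that the following holds for $\kappa<\kappa_0$, for both models, every $K$ satisfying (1.1), every $\beta>0$ and every law of the charges as above.*

*(a)* $\displaystyle\lim_{u\searrow0}\frac{\log\mathsf f(h_c+u)}{\log u}=\frac{1-\kappa}{s}$.

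*(b) At $h=h_c$, for every $x\ge-1$,* $\displaystyle\lim_{n\to\infty}\mathbb P\big(\log Z_n>xAn^\kappa\big)=\frac{W_1(-\zeta x)}{W_1(\zeta)}$.

*(c)* $\mathcal C_n(h_c)=n^{\kappa+s+o(1)}$.

**Theorem 1.2.** *Let $\kappa\in(0,1/2)$ and $h=h_c$. The sequence $n^{-\kappa}\,\mathbb E\max_{0\le m\le n}\log Z_m$ is bounded and has positive lower limit. If it converges, then (a), (b) and (c) hold.*

We know of no earlier renewal model with i.i.d. charges for which a finite critical exponent, different from the pure one, has been identified. Our proof gives no numerical value for $\kappa_0$. We expect Theorem 1.1 to hold for all $\kappa<1/2$, but we have not proved this.

**Remark 1.3.** If $P$ is Poisson with mean $x/\kappa$, then
$$g(t,x):=e^{-x/\kappa}W_{1+t}(x/\kappa)=E[1/\Gamma(1+t-\kappa P)].$$
As $\kappa\to0$ this converges, with its derivatives, to $1/\Gamma(1+t-x)$. Hence $\kappa\zeta\to1$. The equation $\chi(t)=0$ reads $1+\kappa\,\partial_x(x\,\partial_x\log g)=0$ at $x=\kappa\zeta$, and it gives $s\sim\sqrt\kappa$. So neither exponent in (1.2) is sharp for small $\kappa$.

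### 1.4. Outline of the paper

In Section 2 we rescale $\log Z_{u,v}$ at the critical point. The subsequential limits are zero-temperature fields. Because the excursion cost is concave, they regenerate at first passage times over a large family of curves. In particular, their passage times over constant levels form a subordinator.

In Section 3 we assume that this subordinator is stable, and we derive (a)–(c). The main step compares curved and constant barriers, and then continues the resulting identity analytically in the level.

In Section 4 we prove stability for small $\kappa$, through a rigidity theorem for a kinetic equation. Appendix A shows that the limit fields are nondegenerate.

Several ideas come from elsewhere.

- The kinetic equation is of the type found for shock statistics by Menon and Srinivasan [14]; see also [9, 11].
- The passage from scaling limits to discrete exponents follows the scheme used for percolation [12, 16].
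- Appendix A adapts the fractional moment and tilting method of [6]; see also [3].
- A variational problem with the same concave cost, for heavy-tailed charges, appears in [18].

We use standard facts on subordinators [15]. We also use Landau's theorem [19, Chapter II]: the Laplace transform of a positive measure on a half-line is singular at its abscissa of convergence.

## 2. The limit fields

### 2.1. Deterministic inequalities

Put $V(x):=x^\kappa$ and $F(u,v):=A^{-1}\log Z_{u,v}$. We keep $h$ in a compact neighborhood of $h_c$, contained in $(-\infty,0)$ for the copolymer. Then the variables $|\log\Phi(a,b)|$ have uniformly exponential tails. Therefore
$$\varepsilon_n:=\log(n+1)+\max_{0\le a<b\le n}|\log\Phi(a,b)|$$
satisfies $\mathbb P(\varepsilon_n>C\log(n+1)+r)\le e^{-cr}$.

For $0\le u\le v\le w\le n$, the following relations hold up to errors $O(\varepsilon_n)$:
$$F(u,v)\ge-V(v-u),\qquad F(u,w)\ge F(u,v)+F(v,w), \tag{2.1}$$
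$$F(u,w)=\max_{u\le a\le v\le b\le w}\big[F(u,a)-V(b-a)+F(b,w)\big]. \tag{2.2}$$
For (2.2), decompose according to the excursion covering $v$. Set
$$M(u,v):=\max_{u\le a\le b\le v}F(a,b),\qquad \Delta_{u,w}(t):=F(u,w)-F(u,t)-F(t,w)\ge0.$$
The *deficit* $\Delta_{u,w}(t)$ is the cost of forcing a contact at $t$.

If $[u',w']\subset[u,w]$ has length $\ell$, the *deficit after excision* is
$$\Delta^\circ:=\max_{u\le a\le u',\ w'\le b\le w}\big[F(u,a)-V(b-a-\ell)+F(b,w)\big]-F(u,u')-F(w',w).$$
It depends only on the two outer intervals. By (2.2), it is the deficit at the junction when these two intervals are glued together.

**Lemma 2.1.** *Let $F$ be continuous, vanish on the diagonal, and satisfy (2.1) and (2.2) exactly. Let $u\le v\le w$.*

*(i) We have $F(u,w)\le F(u,v)+M(v,w)$ and $F(u,w)\le M(u,v)+F(v,w)$. Moreover*
$$M(u,w)\le M(u,v)+M(v,w),\qquad M(u,w)\le F(u,w)+2V(w-u).$$
*If $(a,b)$ is a maximizer in (2.2), then $\Delta_{u,w}(v)\le V(v-a)$.*

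*(ii) If $x\ge w$ and $a\mapsto F(u,a)-V(x-a)$ attains its maximum over $[u,v]$ at $v$, then $\Delta_{u,w}(v)=0$.*

*(iii) $\Delta_{u,w}(t)$ does not decrease when $[u,w]$ is enlarged.*

*(iv) For $t\in[u',w']$ we have $\Delta^\circ\le\Delta_{u,w}(t)+V(\ell)+2M(u',w')$.*

*(v) If $\Delta^\circ\le V(\ell)\le F(u',t)\wedge F(t,w')$, then $\Delta_{u,w}(t)\le\Delta_{u',w'}(t)$.*

*Proof.* (i) In (2.2) we have $F(u,a)-V(b-a)\le F(u,v)$, by (2.1). This gives the first inequality. The second is symmetric, and the third follows. The last two claims follow from (2.1).

(ii) By concavity, $V(b-a)-V(b-v)\ge V(x-a)-V(x-v)$ for $a\le v\le b\le x$. So we may take $a=v$ in (2.2), and then $F(b,w)-V(b-v)\le F(v,w)$.

(iii) We must show that $F(u,w)+F(t,w')\le F(u,w')+F(t,w)$ for $u\le t\le w\le w'$. Apply (2.2) to $F(t,w')$ at the point $w$, with maximizer $(a,b)$. Apply it to $F(u,w)$ at the point $a$, with maximizer $(a',b')$. Concavity gives
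$$V(b-a)+V(b'-a')\ge V(b-a')+V(b'-a),$$
and (2.1) concludes.

(iv) The maximum defining $\Delta^\circ$ is at most $F(u,w)+V(\ell)$. Now use (i).

(v) Let $(a,b)$ be a maximizer in (2.2) for $v=t$. There are three cases.

- If $a,b\in[u',w']$, then $\Delta_{u,w}(t)\le\Delta_{a,b}(t)$, and (iii) applies.
- If both lie outside, then $F(u,w)\le\Delta^\circ+F(u,u')+F(w',w)\le F(u,t)+F(t,w)$.
- If $a\ge u'$ and $b>w'$, then $F(u,a)\le F(u,t)+V(\ell)$ and $F(b,w)-V(b-a)\le F(w',w)\le F(t,w)-V(\ell)$. The mirror case is identical. ∎

Each argument uses (2.1) and (2.2) a bounded number of times. Hence the conclusions hold for the discrete $F$ up to $O(\varepsilon_n)$.

### 2.2. Tails and compactness

Let $S(n):=\max_{0\le t\le n}F(0,t)$ and $H(n):=\mathbb ES(n)$. Decomposing according to the last excursion gives
$$F(0,v)\le\max_{a<v}[F(0,a)-V(v-a)]+O(\varepsilon_n). \tag{2.3}$$
So when $F(0,\cdot)$ first exceeds a level $z\ge0$, the overshoot is $O(\varepsilon_n)$, and Lemma 2.1(ii) applies. Restarting at $k$ successive passage times, we obtain
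$$\mathbb P\big(S(n)>k(z+C\varepsilon_n)\big)\le\mathbb P(S(n)>z)^k. \tag{2.4}$$

Suppose that $\mathbb EF(0,n)\le n^\kappa$. This is true at $h_c$, where $\mathbb EF(0,n)\le0$. Lemma 2.1(i) gives $H(n)\le\mathbb EM(0,n)\le Cn^\kappa$. Together with (2.4), for $k$ of order $\sqrt r$, it gives
$$\mathbb P(M(0,n)>rn^\kappa)\le Ce^{-c\sqrt r}. \tag{2.5}$$
By (2.1), Lemma 2.1(i) and (2.5), the interpolated fields $n^{-\kappa}F(nu,nv)$ at $h_c$ are tight for locally uniform convergence. We call their subsequential limits *limit fields*.

**Proposition 2.2.** *At $h_c$ we have $\liminf_n n^{-\kappa}H(n)>0$.*

The proof is in Appendix A. With the bound above, this gives the first assertion of Theorem 1.2.

A limit field is continuous and satisfies (2.1) and (2.2) exactly. Its law is invariant under translation and reflection. Its restrictions to intervals with disjoint interiors are independent. Moreover $\mathbb EF(0,x)\le0$ and $H(x)\asymp x^\kappa$. Every rescaling $L^{-\kappa}F(L\cdot,L\cdot)$ is again a limit field.

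Let $\sigma_z:=\inf\{t:F(0,t)\ge z\}$. By Lemma 2.1(ii) and the strong Markov property, $\sigma$ has stationary independent increments. Thus $\mathbb Ee^{-p\sigma_z}=e^{-z\lambda(p)}$. Its renewal function is $H$, so $1/\lambda(p)=\int e^{-px}dH(x)$. Hence
$$\lambda(p)\asymp p^\kappa,\qquad \mathbb P(S(x)\le\delta)\le C\delta x^{-\kappa}. \tag{2.6}$$

### 2.3. Contacts and loops

For a limit field, let $\mathcal T(u,w):=\{t:\Delta_{u,w}(t)=0\}$. We call the components of $[u,w]\setminus\mathcal T(u,w)$ *loops*. By (2.1) and Lemma 2.1(iii),
$$v\in\mathcal T(u,w)\quad\Longrightarrow\quad\mathcal T(u,w)=\mathcal T(u,v)\cup\mathcal T(v,w). \tag{2.7}$$
Maximizers in (2.2) belong to $\mathcal T(u,w)$. It follows that every loop $(a,b)$ satisfies $F(a,b)=-V(b-a)$.

Put $Y(x):=F(0,x)+V(x)\ge0$. The next lemma supplies the boundary conditions that determine $\zeta$ and $s$.

**Lemma 2.3.** *(a) $\mathbb P(Y(x)\le\delta)\le C\delta^2x^{-2\kappa}$.*

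*(b) Let $0<2\eta<x_0<x_1$ and $I=[\eta,x_0-\eta]$. As $\delta\to0$,*
$$\int_{x_0}^{x_1}\mathbb P\big(Y(x)\le\delta,\ \mathcal T(0,x)\cap I\ne\emptyset\big)\,dx=o(\delta^2).$$

*Proof.* By (2.1), $Y(x)\le\delta$ implies $F(0,t)\le\delta$ and $F(t,x)\le\delta$ for all $t\in[0,x]$. Applying (2.6) to the two halves of $[0,x]$ gives (a).

For (b), let $\mathcal E_x$ be the event in the integral. Put $r=C_1\delta$ and $x'=x+Lr$, where $C_1$ and $L$ are large constants. Consider
$$\mathcal G_x:=\{2M(x,x+r)+F(x+r,x')\le-r^\kappa\}.$$
This event is independent of $\mathcal E_x$.

It also has probability at least $c>0$. Indeed, regeneration at $\sigma_{2\ell^\kappa}$ and (2.6) give $\mathbb P(F(0,\ell)\ge\ell^\kappa)\ge c$. Since $\mathbb EF(0,\ell)\le0$ and $F(0,\ell)\ge-\ell^\kappa$, we get $\mathbb P(F(0,\ell)\le-c\ell^\kappa)\ge c$. It remains to take $L$ large.

Suppose that $\mathcal E_x\cap\mathcal G_x$ occurs and $\delta$ is small. For $t\in[x,x+r]$,
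$$F(0,t)+F(t,x')\le-V(x)+\delta-r^\kappa<-V(x').$$
So $[x,x+r]$ lies in a loop $(a,b)$ of $\mathcal T(0,x')$. We have
$$F(0,a)-V(b-a)=F(0,b)\ge-V(b),\qquad F(0,a)-V(x-a)\le\delta-V(x).$$
Hence $\int_x^{b}(V'(t-a)-V'(t))\,dt\le\delta$. For large $C_1$ this forces $a<\eta$, so $\mathcal T(0,x')$ misses $I$.

Let $x^*$ be the supremum of the $y\ge x_0$ for which $\mathcal T(0,y)$ meets $I$. By Lemma 2.1(iii), $x\le x^*\le x+Lr$ on $\mathcal E_x\cap\mathcal G_x$. The integral in (b) is therefore at most
$$C\,\mathbb P(S(\eta)\le\delta)\ \mathbb E\max_J\,\mathrm{Leb}\Big\{x\in J:\max_{t\le\delta^{3/2}}F(x-t,x)\le\delta\Big\},$$
where $J$ ranges over the subintervals of $[x_0,x_1]$ of length $Lr$.

The first probability is $O(\delta)$. The events in braces have probability $O(\delta^{1/4})$ and range of dependence $\delta^{3/2}$. Hoeffding's inequality and a union bound show that the expectation is $o(\delta)$. ∎

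## 3. The exact computation

In this section $\kappa\in(0,1/2)$ is arbitrary. We prove (a)–(c) under the hypothesis

**(S)** *For every limit field there is $C_0>0$ such that $\lambda(p)=C_0p^\kappa$.*

If the sequence in Theorem 1.2 converges, then $H(x)=cx^\kappa$ for every limit field, so (S) holds. Thus this section proves Theorem 1.2, and it reduces Theorem 1.1 to (S).

### 3.1. Step 1: The limit law

Fix $x>0$ and $y<1$. Let $T$ be the first time $t\le x$ at which $F(0,t)\ge V(x-t)-yx^\kappa$, with $T=x$ if there is none. Put $\rho:=1-T/x$. Expectations involving $T$ or $\rho$ are restricted to $\{\rho>0\}$. Lemma 2.1(ii) applies at $T$, and
$$\{F(0,x)>-yx^\kappa\}\subset\{\rho>0\}\subset\{F(0,x)\ge-yx^\kappa\}.$$

Laplace inversion and (1.3) give, for $t\ge0$,
$$\mathbb E(x-\sigma_z)_+^t=\Gamma(1+t)\,x^t\,W_{1+t}(-C_0zx^{-\kappa}). \tag{3.1}$$
For $\xi\ge1$, the process must meet the curve before it reaches the level $(\xi-y)x^\kappa$. At that moment it has $(\xi-\rho^\kappa)x^\kappa$ left to climb. Hence
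$$W_{1+t}(C_0(y-\xi))=\mathbb E\big[\rho^t\,W_{1+t}(C_0-C_0\xi\rho^{-\kappa})\big]. \tag{3.2}$$

By (1.3), $W_{1+t}(C_0-\xi)$ is bounded on the sector $|\arg\xi|<\pi(\frac12-\kappa)$, because there $\mathrm{Re}(\xi p^\kappa)\ge0$ along the contour. So (3.2) extends analytically to this sector. Letting $\xi\searrow0$ gives
$$W_{1+t}(C_0y)=W_{1+t}(C_0)\,\mathbb E[\rho^t]. \tag{3.3}$$
Taking $y=0$ shows that $W_{1+t}(C_0)>0$ for $t\ge0$. So the law of $\rho$ does not depend on $x$, and
$$U(y):=\mathbb P(F(0,x)>-yx^\kappa)=W_1(C_0y)/W_1(C_0).$$
In particular $W_{1-\kappa}\ge0$ on $(-\infty,C_0]$. By Lemma 2.3(a), $W_{1-\kappa}(C_0)=0$.

Suppose that $W_{1-\kappa}(C_0y_0)=0$ for some $y_0<1$. Take $y\in(y_0,1)$, $x=1$ and $t=0$, and differentiate (3.2) at $\xi=y-y_0$. By Fatou's lemma, $C_0(1-(y-y_0)\rho^{-\kappa})$ is almost surely a zero of $W_{1-\kappa}$ on $\{\rho>0\}$. As $y\nearrow1$, we have $1-\rho\le\sigma_{1-y}=o(1-y)$ in probability. So these zeros accumulate at $C_0y_0$, which is impossible.

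Therefore $C_0=\zeta$ for every limit field, and (b) follows.

### 3.2. Step 2: Counting the loops

Let $N(u,v)$ be the number of loops of $\mathcal T(u,v)$ that are longer than $1$. By (2.7), the pair $(\sigma_z,N(0,\sigma_z))$ has stationary independent increments. Let $\nu(dg)$ be the image on the first coordinate of its Lévy measure, weighted by the second coordinate. Then
$$\mathbb E[N(0,\sigma_z);\sigma_z\in\cdot\,]=z\,\nu*\mathbb P(\sigma_z\in\cdot\,). \tag{3.4}$$
Since $N(0,x)\le x\mathbf 1_{x>1}$, we have $\nu(dg)\le Cg^{-\kappa}\mathbf 1_{g>1}dg$. Put
$$\langle\phi\rangle:=\int_0^\infty\phi(x)\,x^{-t-\kappa-1}dx,\qquad \tilde\nu(t):=\int g^{-t}\nu(dg),\qquad\tilde n(t):=\langle\mathbb EN(0,x)\rangle.$$
Both transforms are finite for $t>1-\kappa$.

**Lemma 3.1.** *The zero $s$ exists and lies in $(0,1-\kappa]$. For $t>s$ both transforms are finite and do not depend on the limit field. The abscissa of convergence of $\tilde\nu$ is $s$.*

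*Proof.* Fix $t>1-\kappa$ and put $c_t:=\Gamma(t)\tilde\nu(t)$. By (3.1) and (3.4), for deterministic $z,\rho>0$,
$$\big\langle\mathbb E[N(0,\sigma_{zx^\kappa});\sigma_{zx^\kappa}<\rho x]\big\rangle=c_t\,z\,\rho^t\,W_{1+t}(-\zeta z\rho^{-\kappa}).$$
We repeat the derivation of (3.2), counting the loops before and after $T$. For $\xi\ge1$ this gives
$$c_t(\xi-y)W_{1+t}(\zeta(y-\xi))=\big\langle\mathbb E[N(0,T)W_1(\zeta-\zeta\xi\rho^{-\kappa})]\big\rangle+c_t\,\mathbb E\big[(\xi-\rho^\kappa)\rho^tW_{1+t}(\zeta-\zeta\xi\rho^{-\kappa})\big].$$
Continue this identity to $\xi=0$ as before. With $g(y):=W_{1+t}(\zeta y)$ and $c':=c_t/W_1(\zeta)$, we get
$$\langle\mathbb E[N(0,T)]\rangle=c'\big(g(1)\,\mathbb E[\rho^{t+\kappa}]-y\,g(y)\big).$$
Also $\langle\mathbb E[N(T,x)]\rangle=\tilde n(t)\,\mathbb E[\rho^{t+\kappa}]$. Adding the two and using (3.3),
$$\mathcal N(y):=\big\langle\mathbb E[N(0,x);F(0,x)>-yx^\kappa]\big\rangle=\big(\tilde n(t)+c'g(1)\big)\frac{W_{1+t+\kappa}(\zeta y)}{W_{1+t+\kappa}(\zeta)}-c'y\,g(y).$$

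On the other hand, Lemma 2.3(b) says that when $Y(x)$ is small, one loop covers almost all of $[0,x]$. Lemma 2.3(a) and the bound $N(0,x)\le x\mathbf 1_{x>1}$ provide domination. Hence, as $y\nearrow1$,
$$\mathcal N(1)-\mathcal N(y)=\frac{1-U(y)}{t+\kappa}+o\big((1-y)^2\big).$$
So $\mathcal N'(1)=0$ and $\mathcal N''(1)=U''(1)/(t+\kappa)$. The first condition gives
$$\tilde n(t)=c'\Big[\frac{W_{1+t+\kappa}(\zeta)}{\zeta}\Big(1+\frac{g'(1)}{g(1)}\Big)-g(1)\Big], \tag{3.5}$$
and then $\mathcal N''(1)=c'\,(g'^2/g-g'-g'')(1)=-c'\zeta\chi(t)/g(1)$. The second condition becomes
$$(t+\kappa)\,\Gamma(t)\,\tilde\nu(t)\,\chi(t)=-\zeta\,W_{1-2\kappa}(\zeta)\,W_{1+t}(\zeta). \tag{3.6}$$

We next check that $W_{1-2\kappa}(\zeta)\ne0$. Put $\phi(t):=g'(1)/g(1)$, so that $\chi(t)$ is a positive multiple of $1+\phi(t-\kappa)-\phi(t)$. From (3.3), (3.1) and $T\le\sigma_{1-y}$ for $x=1$, we get $\phi(t)\le\zeta\,\Gamma(1+t)/\Gamma(1+t-\kappa)$. Thus $\phi$ is sublinear, and $\chi\not\equiv0$.

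If $W_{1-2\kappa}(\zeta)$ vanished, (3.5) and (3.6) would give $\tilde n=0$ for the field and all its rescalings. Then there would be no loops, and $F$ would be additive. The variance of $F(0,x)$ would be linear in $x$, contradicting Step 1.

Since $\zeta$ is the first zero of $W_{1-\kappa}$, it follows that $W_{1-2\kappa}(\zeta)<0$. Hence $\chi(0)=\zeta W_1(\zeta)W_{1-2\kappa}(\zeta)<0$. By (3.6), $\chi>0$ on $(1-\kappa,\infty)$. So $s\in(0,1-\kappa]$.

Finally, (3.5) and (3.6) continue both transforms analytically along $(s,\infty)$, and $\tilde\nu$ has a pole at $s$. Landau's theorem completes the proof. ∎

### 3.3. Step 3: The probability of a small deficit

Set $d:=\kappa+s\le1$.

**Lemma 3.2.** *Let $\eta>0$.*

*(a) For every limit field and all $z,L\ge1$,*
$$\mathbb P(\Delta_{-L,L}(0)\le z)\le C_\eta z^{1/\kappa}L^{d-1+\eta}.$$

*(b) There are arbitrarily large $L$ such that every limit field has a point $t\in[L/4,2L/3]$ with*
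$$\mathbb P\big(\Delta_{0,L}(t)<1,\ F(0,t)\wedge F(t,L)>L^\kappa\big)\ge L^{d-1-\eta}.$$

*Proof.* Call a loop of $\mathcal T(0,L)$ *good* if it is longer than $1$, lies in $[L/4,2L/3]$, and $F(0,t)\wedge F(t,L)>L^\kappa$ throughout its closure.

Take $z=3L^\kappa$. Suppose that $\sigma_z\in[L/4,L/3]$, and that $\sigma_{2z}-\sigma_z$ and $\sigma_{3z}-\sigma_{2z}$ are at most $L/3$. By (2.1) and (2.7), every loop of $\mathcal T(\sigma_z,\sigma_{2z})$ longer than $1$ is then good. By (3.4), the mean number of good loops is at least $cL^\kappa\nu([1,L/6])$. By Lemma 3.1, this exceeds $L^{d-\eta}$ for arbitrarily large $L$.

If $(a,b)$ is good, then $\Delta_{0,L}(t)<1$ for $t\in(a,a+1)$, by Lemma 2.1(i). Averaging over $t$ proves (b).

For (a), fix $L_0$ such that $[0,L_0]$ contains a good loop with probability at least $c>0$. Tile $[0,L]$ with blocks of length $L_0$. Suppose that a block contains a good loop and that, independently, its deficit after excision is at most $1$. Then this loop is also a loop of $\mathcal T(0,L)$. To see this, apply Lemma 2.1(v) to its endpoints and Lemma 2.1(iii) to its interior.

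Hence $\mathbb EN(0,L)\ge cL\,\mathbb P(\Delta_{-L,L}(0)\le1)$ for $L\ge L_0$. The last probability is nonincreasing in $L$, and $\tilde n(s+\eta)<\infty$. This proves (a) for $z=1$. Rescaling the field gives the general case. ∎

### 3.4. Step 4: Back to the discrete model

Say that $(h,n)$ is *$\epsilon$-critical* if $h\ge h_c$ and
$$\mathbb E[F_h(0,m)-F_{h_c}(0,m)]\le\epsilon m^\kappa\quad\text{for all }m\le n.$$
For such pairs, (2.5) holds at all lengths up to $n$. Since $F_h\ge F_{h_c}$, the two fields have the same subsequential limits, as $\epsilon\to0$, at all diverging lengths up to $n$.

So for fixed $L$, the estimates of Lemma 3.2 transfer to the rescaled discrete field, with the loss of a factor $2$, once $\epsilon$ is small and the scale is large. They apply equally to deficits after excision.

**Lemma 3.3.** *For every small $\eta>0$ there is $\epsilon>0$ such that*
$$n^{d-6\eta}\le\mathcal C_n(h)\le n^{d+6\eta}$$
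*for all $\epsilon$-critical pairs with $n$ large.*

*Proof.* Put $\ell:=\lceil n^\eta\rceil$, and fix $L$ large as in Lemma 3.2(b). Outside an event of probability $n^{-10}$, the errors in $O(\log n)$ applications of Lemma 2.1 add up to $o(\ell^\kappa)$.

*Upper bound.* The Gibbs probability of a contact at $i$ is $\exp(-A\Delta_{0,n}(i))$. So it suffices to estimate $\mathbb P(\Delta_{0,n}(i)\le\ell^\kappa)$.

Let $I_k$ be the interval of center $i$ and radius $\ell_k=L^k\ell$. Let $k_*$ be the last index with $I_k\subset[0,n]$. Let $\ell_j^\kappa M_j$ be the sum of the values of $M$ on the components of $I_j\setminus I_{j-1}$, with $I_{-1}=\emptyset$. Put
$$X_k:=1+(\Delta^\circ_k)_+/\ell_{k-1}^\kappa,$$
where $\Delta_k^\circ$ is the deficit after excision of $I_{k-1}$ from $I_k$. The pairs $(X_k,M_k)$ are independent, and $\mathbb EX_k^{-2/\kappa}\le C_\eta L^{d-1+\eta}$ by Lemma 3.2(a).

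If $\Delta_{0,n}(i)\le\ell^\kappa$, then Lemma 2.1(i), (iii) and (iv) give, for all $k\le k_*$,
$$X_k\le U_k:=C\Big(1+\sum_{j<k}2^{-\kappa(k-1-j)}M_j\Big).$$
Now $\prod_kU_k\le\prod_j\exp(C\log^2(2+M_j))$. By (2.5), each factor has all moments bounded uniformly in $L$. We bound the indicator of the event by $\prod_k(U_k/X_k)^{2(1-\eta)/\kappa}$ and apply Hölder's inequality:
$$\mathbb P(\Delta_{0,n}(i)\le\ell^\kappa)\le\big(C_\eta L^{(1-\eta)(d-1+\eta)}\big)^{k_*}\le L^{(d-1+3\eta)k_*}.$$
Summing over $i$, the mean number of contacts is $O(n^{d+4\eta})$.

In the copolymer, given $\tau$, an excursion is negative with probability at most $\exp\sum(\beta\omega_i+h)$, the sum running over its sites. Since $h<0$, negative excursions longer than $\ell$ contribute $o(1)$. This proves the upper bound for both models.

*Lower bound.* Fix $i\in[n/3,n/2]$, and first consider the system $[0,n-\ell]$. Let $J_0=[i-\ell,i+\ell]$. With probability at least $c$, we have $F\ge V(|J_0|)$ on both halves of $J_0$. The deficit at $i$ in $J_0$ is at most $V(\ell)+O(\varepsilon_n)$.

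Build $J_k$ from $J_{k-1}$ by adding two outer pieces of total length $L|J_{k-1}|$, in the proportion given by Lemma 3.2(b). Independently for each $k$, the following two conditions hold with probability at least $\frac12L^{d-1-\eta}$:

- the deficit after excision of $J_{k-1}$ is at most $V(|J_{k-1}|)$;
- $F\ge V(L|J_{k-1}|)$ on each new piece.

In that case, by Lemma 2.1(v), the deficit at $i$ grows by at most $O(\varepsilon_n)$. Moreover $F\ge V(|J_k|)$ on both sides of $i$, so the construction can be repeated.

Stop at the last $k$ with $|J_k|\le n/4$. The deficit after excision of $J_k$ from the whole system is at most $V(|J_k|)$ with probability at least $c(L)>0$. This follows from Lemma 3.2(b), with a larger value of $L$, and Lemma 2.1(iii). Altogether,
$$\mathbb P\big(\Delta_{0,n-\ell}(i)\le2\ell^\kappa\big)\ge c\,n^{d-1-2\eta}.$$

Now insert at $i$ an independent block of length $\ell$. With probability at least $c$ it has $F\ge3\ell^\kappa$. In the resulting system $[0,n]$ we then have
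$$F(0,n)\ge F(0,i)+F(i+\ell,n)+3\ell^\kappa.$$
On the other hand, restrict $Z_n$ to configurations with no active site in the block. Summing over the last contact $a\le i$ and the first contact $b\ge i+\ell$, we find that $A^{-1}$ times the logarithm of the restricted sum is at most
$$F(0,i)+F(i+\ell,n)+\Delta^\circ+O(\varepsilon_n).$$
For the copolymer this uses $V(i-a)+V(b-i-\ell)\ge V(b-a-\ell)$.

So on the event constructed, the block contains an active site with Gibbs probability at least $1/2$. Summing over $cn/\ell$ disjoint blocks gives the lower bound. ∎

Taking $h=h_c$ proves (c).

For (a), let $m=m(u)$ be the largest integer such that $(h_c+u,m)$ is $\epsilon$-critical. It is finite, and it tends to infinity as $u\searrow0$. Adding one site changes $\mathbb EF(0,m)$ by $O(\log m)$. Hence
$$\tfrac12\epsilon m^\kappa\le\frac1A\int_{h_c}^{h_c+u}\mathcal C_m(h)\,dh\le\epsilon m^\kappa.$$
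By Lemma 3.3, $m^{-s-7\eta}\le u\le m^{-s+7\eta}$.

Iterating $\mathbb EM(0,2n)\le2\,\mathbb EM(0,n)+C\log n$ from $n=m$ gives
$$\mathsf f(h_c+u)\le Cm^{\kappa-1}.$$
By convexity in $h$, $\mathbb EF_{h_c+6u/\epsilon}(0,m)\ge\mathbb EF_{h_c}(0,m)+3m^\kappa\ge m^\kappa$. Hence
$$\mathsf f(h_c+6u/\epsilon)\ge Am^{\kappa-1}.$$
As $\eta$ is arbitrary, (a) follows.

## 4. Self-similarity of the limit fields

It remains to prove (S) for small $\kappa$. We assume $\kappa\le1/8$ and change units. From now on
$$V(x):=x^\kappa/\kappa,\qquad D(x):=V'(x)=x^{\kappa-1},$$
and $F$ is a limit field multiplied by $\mu/\kappa$. We take $\mu=1$, except in Step 1 and in the proof of Lemma 4.2, where any $\mu\ge1$ is allowed.

By (2.6), $\sigma$ has no drift and no killing. Let $f(x)$ be the mass of $(x,\infty)$ under its Lévy measure. The function $B(x):=x^\kappa f(x)$ is bounded, and we must show that it is constant.

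### 4.1. Step 1: A kinetic equation

Let $T$ be the first time $t\le x$ with $F(0,t)\ge\delta-V(x)+V(x-t)$, and $T=x$ if there is none. Put $R^x_\delta:=x-T$. Lemma 2.1(ii) applies at $T$ for every $\mu\ge1$. So $\delta\mapsto R^x_\delta$ is a nonincreasing Markov process. In this step, constants depend only on an upper bound for $B$.

**Lemma 4.1.** *As $\delta\to0$, the functions $\Theta_\delta(x,y):=\delta^{-1}\mathbb P(R^x_\delta<y)$ converge in $L^1((0,x),dy)$, locally uniformly in $x$. The limit $\Theta$ is nondecreasing in $y$, and $\Theta(x,y)\le f(x-y)$ a.e. With $\Pi(x,dw):=d_w\Theta(x,w)$, we have in the sense of distributions*
$$(\partial_x+\partial_y)\Theta(x,y)=\int_y^x\Pi(x,dw)\,(D(w)-D(x))\,\Theta(w,y). \tag{4.1}$$
*If $\mu=1$, then $\Theta(x,0+)=0$.*

*Proof.* Since $T\le\sigma_\delta$, we have $\Theta_\delta(x,y)\le\delta^{-1}\mathbb P(\sigma_\delta>x-y)\le C(x-y)^{-\kappa}$.

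Replacing $x$ by $x+\epsilon$ raises the barrier at time $x-w$ by
$$e(w)=\int_0^\epsilon(D(w+u)-D(x+u))\,du\le\epsilon\,(D(w)-D(x)).$$
Regeneration at $T$ gives the exact identity
$$\Theta_\delta(x+\epsilon,y+\epsilon)-\Theta_\delta(x,y)=\int_{[y,x]}d_w\Theta_\delta(x,w)\;e(w)\,\Theta_{e(w)}(w+\epsilon,y+\epsilon). \tag{4.2}$$
Since $(D(w)-D(x))w^{1-\kappa}\le1-w/x$, the right side has $L^1(dy)$ norm at most $C\epsilon x^{-\kappa}$. So the maps $x\mapsto\Theta_\delta(x,\cdot)$ are equicontinuous. Being monotone in $y$ and dominated, they converge along a subsequence.

For a subsequential limit, put
$$\mathcal Au(x):=\int_0^x\Theta(x,y)u'(y)\,dy.$$
Telescoping with the Markov property gives $u(x)-\mathbb Eu(R^x_\delta)=\int_0^\delta\mathbb E\,\mathcal Au(R^x_r)\,dr$ for smooth $u$. This determines $\mathcal A$, so the full limit exists.

Now integrate (4.2) against a test function, let $\delta\to0$, divide by $\epsilon$, and let $\epsilon\to0$. This gives (4.1). The region $x-w<g$ contributes $O(g^{1-\kappa})$, uniformly in both limits.

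Finally, let $\mu=1$ and $y<x/4$. By (2.1), $R^x_\delta<y$ implies both $S(x/2)\le\delta$ and $F(b,x-y)\le\delta+V(y)$ for all $b\in[x/2,x-y]$. These two events are independent. By (2.6), $\Theta(x,y)=O(y^\kappa)$ as $y\to0$. ∎

Put $\mathcal Ku(x):=\int\Pi(x,dw)(D(w)-D(x))u(w)$. Testing (4.1) against $u'$ gives
$$(\mathcal Au)'=\mathcal A(u')+\mathcal K\mathcal Au \tag{4.3}$$
for $u\in C^2[0,\infty)$ with $u'(0)=0$. When $\mu=1$ the condition $u'(0)=0$ is not needed.

We also need lower bounds on $\Theta$. At time $T$, the height left to climb before $\sigma_\delta$ is $V(x)-V(x-T)$. Hence, at continuity points and for $g'<g\le x/2$,
$$\Theta(x,x-g')\ge f(g)-C(g-g')^{-\kappa}g^{1-\kappa}x^{\kappa-1}. \tag{4.4}$$
If $T\le(1-\epsilon)x$, this height is at most $x^\kappa\log(1/\epsilon)$. It is climbed within time $\epsilon x$ with probability at least $c_\epsilon$. Hence
$$f(g)-f(x)\ge c_\epsilon\,[\Theta(x,x-g)-\Theta(x,\epsilon x)].$$

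Define the *shape* at scale $x$ by
$$\theta_x(t):=x^\kappa\Theta(x,tx)\le C(1-t)^{-\kappa}.$$
Call $x$ *$\delta$-flat* if $f(\delta x)-f(x)\le\delta x^{-\kappa}$. The two lower bounds show that for every $\epsilon>0$ there is $\delta>0$, independent of $\kappa$, such that
$$x\text{ is $\delta$-flat}\quad\Longrightarrow\quad|\theta_x(t)-B(x)|\le\epsilon\ \text{ for }t\in[\epsilon,1-\epsilon]. \tag{4.5}$$

### 4.2. Step 2: The shape is almost constant

From now on constants are absolute and $\kappa$ is small. The symbol $o(1)$ refers to $\kappa\to0$, uniformly in the limit field and in $x$. A dot denotes $x\,d/dx$.

**Lemma 4.2.** *We have $c\le B\le10$.*

*Proof.* Suppose that $\sup B>10$. Choose $\mu>1$ so that the supremum becomes $10$, and rescale so that $B(1)\ge10-\kappa$. For each fixed $\delta$, all $x\in[\kappa^2,1]$ are then $\delta$-flat. By (4.5), the function
$$\Lambda_2(x):=\int_0^12t\,\theta_x(t)\,dt$$
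is at least $9$ on $[\kappa^2,1]$. Applying (4.3) to $u(w)=w^2$ and writing $t=w/x$, we find
$$\dot\Lambda_2(x)=\kappa\Lambda_2(x)+x^\kappa\int\Pi(x,dw)\,t\,\big[(1-t^{1-\kappa})\Lambda_2(w)-2(1-t)\big].$$
For $x\ge1$, as long as $\Lambda_2\ge8$ on $[\kappa^2,x]$, the bracket is nonnegative for $t\ge\kappa^2$. Then $\dot\Lambda_2\ge8\kappa-C\kappa^2>0$. So $\Lambda_2$ increases to infinity, although it is bounded. This proves the upper bound.

For the lower bound, take $\mu=1$, $L=\lceil e^{1/\kappa}\rceil$ and $z=4V(L)\le C/\kappa$. Lemma 2.1(i) gives $\mathbb EM(0,L)\le2V(L)$. By independence of the unit blocks, $\mathbb P(\sigma_z\le1)\le1/L$. Therefore $e^{-z\lambda(1/\kappa)}\le2e^{-1/\kappa}$, that is, $\lambda(1/\kappa)\ge c$.

This holds for all rescalings of the field, so $\lambda(p)\ge cp^\kappa$. Since $\lambda(p)\le f(\epsilon/p)+C\epsilon^{1-\kappa}p^\kappa$, we obtain $B\ge c$. ∎

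By (4.4), it follows that $\theta_x(t)\ge c$ for $t\ge1-c$. The next lemma extracts from (4.1) a pair of scalar equations.

**Lemma 4.3.** *There exist $\gamma\ge0$ and a positive nondecreasing $C^1$ function $\psi$ on $(0,\infty)$ such that*
$$\psi(x)=\int_0^x\Theta(x,y)\big(\gamma+D(y)\psi(y)\big)dy,\qquad\psi'(x)=D(x)\int_0^x\Theta(x,y)\psi'(y)\,dy. \tag{4.6}$$
*Moreover $\dot\psi\le C\psi$, and $\psi(tx)\le2t^c\psi(x)$ for $t\le1$.*

*Proof.* Let $\phi_n$ be smooth and nondecreasing, equal to $0$ on $[0,1/n]$ and to $1$ on $[2/n,\infty)$. The Volterra equation
$$\psi_n'=\mathcal A\phi_n+D\,\mathcal A\psi_n \tag{4.7}$$
has a nondecreasing $C^1$ solution that vanishes on $[0,1/n]$.

Let $u'=\phi_n+D\psi_n$. Since $D\mathcal A\psi_n=\mathcal A(D\psi_n)+\mathcal K\psi_n$, equation (4.7) reads $\psi_n'=\mathcal A(u')+\mathcal K\psi_n$. By (4.3), $\mathcal Au$ solves the same equation. Gronwall's lemma gives
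$$\psi_n=\mathcal Au=\int_0^x\Theta\,(\phi_n+D\psi_n)\,dy.$$
In particular $D\psi_n\ge c$ on $[4/n,\infty)$.

We claim that $\psi_n(x/L)\le\psi_n(x)/2$ for a large constant $L$. Otherwise the last formula gives
$$\int_{x'/\sqrt L}^{x'}\Theta(x',y)D(y)\,dy\le2\qquad\text{for all }x'\in[x/\sqrt L,x].$$
Given $\delta$, this range contains a $\delta$-flat point when $L$ is large and $\kappa$ is small, by pigeonhole and $B\le10$. At that point, (4.5) and $B\ge c$ make the integral exceed $2$ if $\delta$ is small. This proves the claim.

For $x\ge4/n$, (4.7) gives
$$\psi_n'(x)\le C\frac{\psi_n(x)}x+Cx^{\kappa-1}\int_{x/2}^x(x-y)^{-\kappa}\psi_n'(y)\,dy.$$
Iterating once yields $\dot\psi_n\le C\psi_n$ for $x\ge8/n$.

So along a subsequence $\psi_n/\psi_n(1)\to\psi$ and $1/\psi_n(1)\to\gamma$. Since $\Theta(x,0+)=0$, we have $\mathcal A\phi_n\to0$, and (4.6) follows. ∎

Introduce
$$v:=\gamma+D\psi,\qquad G:=\gamma/v,\qquad r:=\dot\psi/\psi,\qquad Q_x(dt):=\frac{\theta_x(t)\,v(tx)}{D(x)\psi(x)}\,dt.$$
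The first equation in (4.6) says that $Q_x$ is a probability on $(0,1)$. It also gives $D\psi\ge c\gamma$. The second equation becomes
$$r(x)=\int Q_x(dt)\;t^{-\kappa}\,r(tx)\,(1-G(tx)). \tag{4.8}$$
It also says that $r(x)$ is the average of $x^\kappa\Theta(x,y)$ against $d\psi(y)/\psi(x)$. So by (4.5) and Lemma 4.3, $r$ is close to $B$ at flat scales.

**Lemma 4.4.** *For small $\kappa$ we have $\gamma>0$. Moreover $B=1+o(1)$, $r=1+o(1)$, and $\theta_x(t)=1+o(1)$ for each $t\in(0,1)$.*

*Proof.* Take any sequence of limit fields with $\kappa\to0$, and pass to subsequences freely. The monotone functions $\xi\mapsto f(e^{\xi/\kappa})$ converge a.e. Write the limit as $e^{-\xi}b(\xi)$, so that $c\le b\le10$.

For fixed $\delta$, the integral of $f(\delta e^{\xi/\kappa})-f(e^{\xi/\kappa})$ over a bounded interval is $O(\kappa)$. So for a.e. $\xi$, the scale $e^{\xi/\kappa}$ is eventually $\delta$-flat for every $\delta$. For such $\xi$,
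$$r(te^{\xi/\kappa})\to b(\xi)\quad\text{locally uniformly in }t\in(0,1].$$

The functions $\xi\mapsto\kappa\log(D\psi/\gamma)(e^{\xi/\kappa})$ have the bounded derivative $r-1+\kappa$. They converge either to $J\equiv\infty$, which covers the case $\gamma=0$, or to a function $J\ge0$ with $J'=b-1$.

Let $[\xi_1,\xi_2]\subset\{J>0\}$, with endpoints as above. On a neighborhood of this interval, $G$ is exponentially small in $1/\kappa$. Run the Markov chain $x\mapsto tx$, where $t$ has law $Q_x$, from $e^{\xi_2/\kappa}$ until it falls below $e^{\xi_1/\kappa}$.

By Lemma 4.3, the step $\log(1/t)$ has a density at most $C(1+u^{-\kappa})e^{-cu}$ at $u$. So the mean number of steps is $O(1/\kappa)$, and the overshoot is tight. Iterating (4.8) for the nonnegative function $x^{-\kappa}r$, we get
$$e^{-\xi_2}b(\xi_2)\ge e^{-\xi_1}b(\xi_1).$$
By monotonicity, $b$ is a positive multiple of $e^\xi$ on each component of $\{J>0\}$.

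Such a component cannot be unbounded, because $c\le b\le10$. It cannot be bounded either, because $J$ would be convex on it and vanish at both ends. Hence $J\equiv0$ and $b\equiv1$. Thus $\gamma>0$ eventually, and $B(1)\to1$.

Since the sequence was arbitrary, $B=1+o(1)$ uniformly. So every scale is flat, and the other claims follow. ∎

### 4.3. Step 3: The amplitude is controlled by the shape

Define the *amplitude* and the two oscillations
$$\Lambda(x):=\int_0^1\theta_x(t)\,dt,\qquad\Omega:=\operatorname{osc}\Lambda+\|\dot\Lambda\|,\qquad\Sigma:=\sup_{x,x'}\int_0^1|\theta_x-\theta_{x'}|\,t^{-1/4}dt.$$
Here $\|\cdot\|$ is the supremum norm on $(0,\infty)$. By Lemma 4.4, $\Sigma=o(1)$.

**Lemma 4.5.** $\Omega\le C\sqrt\kappa\,\Sigma$.

*Proof.* Put $a:=r-1+\kappa=o(1)$ and $\Sigma':=\Sigma+\|a\|$. The function $p:=\log(D\psi/\gamma)$ satisfies $\dot p=a$ and $G=1/(1+e^p)$.

Since $|\dot v|\le\|a\|v$, we have $v(tx)/v(x)=1+O(\|a\|t^{-1/8})$. The normalization of $Q_x$ then gives
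$$1-G=\Lambda+O(\|a\|). \tag{4.9}$$
The function $m(x):=\int t^{-\kappa}Q_x(dt)$ equals $1+\kappa(1+o(1))$, and $\operatorname{osc}m\le C\kappa\Sigma'$. Define $G_0\sim\kappa$ by $(1-G_0)m(1)=1$, and put $b:=G-G_0$. Expanding (4.8), we obtain
$$a(x)-\int a(tx)\,Q_x(dt)=-b(x)+O(\mathcal E),\qquad\mathcal E:=o(1)\|b\|+\kappa\Sigma'.$$
Here we used $\|\dot b\|\le\|G\|\|a\|=O(\mathcal E)$.

Let $\bar a(x):=\int_0^1a(tx)\,dt$, so that $\dot{\bar a}=a-\bar a$. Then
$$|a(tx)-a(x)|\le(2+\log(1/t))\,\|\dot{\bar a}\|.$$
So replacing $Q_x(dt)$ by $dt$ above costs only $o(1)\|\dot{\bar a}\|$. After absorbing this error, $\dot{\bar a}=-b+O(\mathcal E)$.

Therefore $q:=p-\bar a$ satisfies $\dot q=\bar a$ and
$$\ddot q=\varphi(q)+O(\mathcal E),\qquad\varphi(q):=G_0-\frac1{1+e^q}=-b+O(\mathcal E).$$
The function $\varphi$ is increasing and $\dot q$ is bounded. This forces $|\varphi(q)|\le C\mathcal E$ everywhere. Indeed, suppose that $\varphi(q)$ exceeds the error bound at some point. Moving in a direction in which $q$ does not decrease, $\ddot q$ stays bounded below by a positive constant, so $\dot q$ is unbounded. The other sign is symmetric.

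Hence $\|b\|\le C\mathcal E$, which gives $\|b\|\le C\kappa\Sigma'=o(\kappa)$. It follows that $\operatorname{osc}q\le C\Sigma'$ and $\|\ddot q\|\le C\kappa\Sigma'$. The inequality $\|\dot q\|^2\le C\operatorname{osc}q\,\|\ddot q\|$ and the identity $a=\dot q+\ddot q$ give $\|a\|\le C\sqrt\kappa\,\Sigma'$. Thus $\|a\|\le C\sqrt\kappa\,\Sigma$. By (4.9), $\operatorname{osc}\Lambda\le C\sqrt\kappa\,\Sigma$.

Finally, (4.3) with $u(w)=w$ gives
$$(1-\kappa)\Lambda+\dot\Lambda=x^\kappa\int\Pi(x,dw)\big(1-(w/x)^{1-\kappa}\big)\Lambda(w).$$
The positive kernel on the right has mass $(1-\kappa)\int\theta_x(t)t^{-\kappa}dt$. Hence $\operatorname{osc}\dot\Lambda\le C(\operatorname{osc}\Lambda+\kappa\Sigma)$. As $\Lambda$ is bounded, $\|\dot\Lambda\|\le\operatorname{osc}\dot\Lambda$. ∎

### 4.4. Step 4: The shape is controlled by the amplitude

**Lemma 4.6.** $\Sigma\le C\,\Omega$.

*Proof.* We change the unknown so that $\Lambda$ becomes boundary data. Put
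$$E(x,y):=\frac1x\Big(y\,\Theta(x,y)+\int_y^x\Theta(x,w)\,dw\Big).$$
Then $E(x,0)=x^{-\kappa}\Lambda(x)$ and $E(x,dw)=(w/x)\Pi(x,dw)$. Write $\partial:=\partial_x+\partial_y$. Equation (4.1) becomes
$$\partial E(x,y)=\int_y^xq_x(w,y)\,E(x,dw),\qquad q_x(w,y):=(D(w)-D(x))E(w,y)-\frac1w+\frac1x. \tag{4.10}$$

Call a function $\phi(w,y)$ *negligible* if $\int_0^y|\phi(w,\cdot)|\le o(1)\,w\,(y/w)^{3/4}$ for all $y\le w$. By Lemma 4.4, $w^\kappa E-1$ is negligible. Moreover
$$|q_x(w,y)|\le\Big(\frac1w-\frac1x\Big)\big(|w^\kappa E(w,y)-1|+\kappa\big).$$
So by (4.10), $w^{1+\kappa}\partial E(w,y)$ is negligible. Hence so is $w^2k_x$, where
$$k_x:=(\partial_w+\partial_y)q_x=(D(w)-D(x))\,\partial E+D'(w)E+w^{-2}.$$

Now take two rescalings of the field, with functions $E_1$ and $E_2$. Write
$$E_1(x,y)-E_2(x,y)=e_0(x)+e(x,y),\qquad e(x,0)=0.$$
Then $|e_0|+|\dot e_0|\le C\Omega x^{-\kappa}$ and $|e(x,y)|\le C(y/x)(x-y)^{-\kappa}$. So the norm
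$$|||e|||:=\sup_{0<y\le x}\ x^{\kappa+1/2}\,y^{-3/2}\int_0^y|e(x,\cdot)|$$
is finite. With $q_x$ and $k_x$ built from $E_1$, we have
$$\partial e=-e_0'+\int_y^xq_x(w,y)\,e(x,dw)+\int_y^x(D(w)-D(x))\big(e_0(w)+e(w,y)\big)E_2(x,dw). \tag{4.11}$$

Fix $y_0\le1$. Let $\varphi$ be a smooth nonincreasing function of $(1-x+y)/y_0$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. It is constant along the characteristics of $\partial$. Multiply (4.11) by $\varphi\operatorname{sgn}e$ and integrate over $0<y<x<1$. The left side is at least $\int_0^{y_0}|e(1,\cdot)|$. On the right, only $x\ge1-2y_0$ contributes. We bound the three $y$-integrals at fixed $x$.

The first is at most $C\Omega x^{-1-\kappa}(x\wedge y_0)$.

With $t=w/x$, the third is at most
$$C(\Omega+|||e|||)\,(y_0/x)^{1/2}\int t^{1/2}(1-t)\,\Pi_2(x,dw)\le o(1)\,(\Omega+|||e|||)\,y_0^{1/2}x^{-1/2-\kappa}.$$
The last step is an integration by parts and Lemma 4.4.

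For the second, we suppress $x$ and put $\Psi(w):=\int_0^w\varphi(y)q(w,y)\,dy$. We claim the Kato-type inequality
$$\int_0^x\varphi(y)\operatorname{sgn}e(y)\int_y^xq(w,y)\,e(dw)\,dy\ \le\ \int_0^x|e(w)|\Big(|\Psi'(w)|+2\int_0^w\varphi\,|k|\,dy\Big)dw. \tag{4.12}$$
To prove it, replace $\operatorname{sgn}$ by $j'$, where $j(u)=\sqrt{u^2+\epsilon^2}-\epsilon$, and suppose first that $e$ is smooth. The function
$$\mathcal B(w,y):=j(e(w))-j(e(y))-j'(e(y))\,(e(w)-e(y))$$
vanishes quadratically at $w=y$, and $0\le\mathcal B\le2|e(w)|+\epsilon\wedge|e(y)|$. Also
$$j'(e(y))\,e'(w)=(j\circ e)'(w)-\partial_w\mathcal B.$$
Since $q(x,y)=0$, integrating by parts in $w$ turns the left side of (4.12) into
$$-\int j(e)\,\Psi'+\iint\varphi\,\mathcal B\,\partial_wq.$$
Here $\partial_wq=k-\partial_yq\le k$, because $E_1$ is nondecreasing in $y$.

The resulting inequality passes to our $e$ by mollification. Indeed, $(x-w)e(dw)$ is a finite measure, and $w\mapsto q(w,\cdot)$ is continuous in $L^1$ with norm $O(x-w)$. Letting $\epsilon\to0$ proves (4.12).

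Next,
$$\Psi'(w)=\int_0^w\varphi\,k\,dy+\int_0^w\varphi'(y)\big(q(w,y)-q(w,0)\big)dy+\varphi(w)\,q(w,0).$$
The quantity $w\,(q(w,tw)-q(w,0))$ is $o(1)$ for fixed $t$, and it is bounded by $Ct(1-t)^{-\kappa}$. Also $w\,q(w,0)=o(1)$, and $w^2k$ is negligible. So the bracket in (4.12) is at most
$$o(1)\,w^{-1}\min\big(1,(y_0/w)^{3/4}\big).$$
Summing over dyadic ranges of $w$, the second term is at most $o(1)\,|||e|||\,y_0^{1/2}x^{-1/2-\kappa}$.

Integrating the three bounds over $x$ gives
$$y_0^{-3/2}\int_0^{y_0}|e(1,\cdot)|\le C\Omega+o(1)\,|||e|||.$$
By rescaling, the same holds at every $x$. Hence $|||e|||\le C\Omega$.

Finally, inverting the definition of $E$,
$$\Theta_1(1,y)-\Theta_2(1,y)=e_0(1)+\frac{e(1,y)}y-\int_y^1\frac{e(1,w)}{w^2}\,dw.$$
The $L^1(y^{-1/4}dy)$ norm of the right side is at most $C(\Omega+|||e|||)$. ∎

*Proof of Theorem 1.1.* Lemmas 4.5 and 4.6 give $\Sigma\le C\sqrt\kappa\,\Sigma$. So $\Sigma=0$ when $\kappa$ is below an absolute constant $\kappa_0$. Then $\Theta$ is homogeneous of degree $-\kappa$. By Lemma 4.1 and (4.4), $f(g)=\lim_{x\to\infty}\Theta(x,x-g)$ at continuity points. Hence $f$ is a multiple of $g^{-\kappa}$. This is (S), and Section 3 gives (a)–(c). ∎

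## Appendix A: Proof of Proposition 2.2

We return to the discrete model and to $V(x)=x^\kappa$.

### A.1. A polynomial lower bound

We first show that $H(n)\ge n^{\kappa/5}$ at $h_c$ for all large $n$. Suppose that this fails for a large $n$. Put
$$z:=n^{\kappa/5}\log^2n,\qquad\gamma:=1/(Az),\qquad g:=n^{1/4}.$$
Let $T$ be the first time at which $F(0,T)>z$. By (2.4), $\mathbb P(T\le n)\le n^{-10}$. For $m\le n$,
$$Z_m\le e^{Az}\Big(1+\sum_{a<b\le m}\mathbf 1_{T\le b}\,\Phi(a,b)\,Z_{b,m}\Big).$$
Raise this to the power $2\gamma$ and take expectations. The factor $Z_{b,m}$ is independent of the other two, to which we apply the Cauchy–Schwarz inequality. This gives $\max_{m\le n}\mathbb EZ_m^{2\gamma}\le C$.

For $m\in[n/2,n]$, write $Z_m=Z'+Z''$, where $Z''$ collects the configurations with at least $g$ consecutive inactive sites.

For pinning, such a configuration contains an excursion longer than $g$. For the copolymer, a positive run of length $j$ has weight $\sum_k2^{-k}K^{*k}(j)\le Ce^{-cj^\kappa}$, because $\sum_jK(j)e^{cj^\kappa}<2$ for small $c$. In both cases
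$$\mathbb E(Z'')^\gamma\le Cn^2e^{-c\gamma g^\kappa}.$$

Every configuration in $Z'$ has at least $cn/g$ active sites. Let $\mathbb E_\delta$ denote expectation when the law of each charge is tilted by $e^{\delta\omega_i}$, with $0\le\delta\le1$. As a function of $\omega_i$, we have $Z'=P+Qe^{\beta\omega_i}$.

Conditionally on the other charges, the covariance of $(Z')^\gamma$ and $\omega_i$ is at least $c\gamma Q(P+Q)^{\gamma-1}$. The conditional mean of $(Z')^{\gamma-1}Qe^{\beta\omega_i}$ is at most $CQ(P+Q)^{\gamma-1}$. Summing over $i$,
$$\partial_\delta\,\mathbb E_\delta(Z')^\gamma\ge c\gamma\,(n/g)\,\mathbb E_\delta(Z')^\gamma.$$
At $\delta=n^{-1/2}$, the Cauchy–Schwarz inequality gives $\mathbb E_\delta(Z')^\gamma\le C$. So $\mathbb E(Z')^\gamma\le Ce^{-c\gamma\sqrt n/g}$.

Altogether, $\mathbb EZ_m^\gamma\le e^{-n^c}$ for $m\in[n/2,n]$. Consequently
$$\sup_{a,b}\mathbb E\Phi(a,b)^\gamma\sum_{0\le a<n\le b}\mathbb EZ_a^\gamma\;K(b-a)^\gamma<1,$$
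and by continuity this remains true for $h$ slightly above $h_c$. For $m\ge n$ we have
$$Z_m=\sum_{a<n\le b\le m}Z_aK(b-a)\Phi(a,b)Z_{b,m}.$$
By induction, $\sup_m\mathbb EZ_m^\gamma<\infty$ for such $h$. Then $\mathsf f(h)=0$, a contradiction.

### A.2. The sharp lower bound

Suppose that $\liminf_n n^{-\kappa}H(n)=0$ at $h_c$. For $h>h_c$ we have $n^{-\kappa}H_h(n)\to\infty$. Let $n=n_h$ minimize this ratio over the large integers covered by A.1, and put $\mathsf H:=H_h(n)$. As $h\searrow h_c$,
$$n\to\infty,\qquad n^{\kappa/5}\le\mathsf H=o(n^\kappa).$$

For integers $b\ge0$, define
$$\sigma^b_z:=n^{-1}\min\{t:F(0,t)/\mathsf H+bt/n>z\}.$$
For fixed $b$ and $L$, eventually $b\mathsf H/n\le V'(Ln)$. So (2.3) and Lemma 2.1(ii) apply at these times, up to the horizon $Ln$, with errors $o(\mathsf H)$ in probability.

Along a subsequence, therefore, $\mathbb E\exp(-p\sigma_z^b)\to\exp(-z\lambda_b(p))$. Each $\lambda_b$ is either a Bernstein function or identically infinite.

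By (2.4) we have uniform integrability, so the renewal function of the limit for $b=0$ is $\lim H_h(xn)/\mathsf H$. This holds first for $x<1$, where the limit lies in $[x^\kappa,1]$. Thus $\lambda_0$ is finite and nonzero. Then (2.4) extends the identity to all continuity points $x$. By the choice of $n$, the limit is at least $x^\kappa$. Hence
$$\lambda_0(p)\le Cp^\kappa\qquad\text{for all }p>0.$$

At time $\sigma^b_z$, the rescaled height left to climb before $\sigma_z^0$ is $b\sigma^b_z+o(1)$. So
$$\lambda_0(p)=\lambda_b\big(p+b\lambda_0(p)\big).$$
Let $\Xi$ be the inverse function of $\lambda_0$. Then $\lambda\mapsto\Xi(\lambda)+b\lambda$ is the inverse of the Bernstein function $\lambda_b$. The inequality $\lambda_b'''\ge0$ reads
$$(\Xi'+b)\,\Xi'''\le3(\Xi'')^2.$$
Letting $b\to\infty$ gives $\Xi'''\le0$. Hence $\Xi$ grows at most quadratically, and for $p\ge1$
$$p=\Xi(\lambda_0(p))\le C(1+p^{2\kappa}).$$
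This is false for large $p$, because $\kappa<1/2$. ∎
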